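\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}

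\title[Exotic Dehn twists, divisibility, and stabilization]{Exotic Dehn twists on sums of 4-manifolds, divisibility, and stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for the Dehn twist along the neck of a connected sum of spin 4-manifolds to be exotic. It contains a recent theorem of Konno, which requires basic classes divisible by 8. It also applies to manifolds none of whose mod 2 basic classes is divisible by 4, and to sums of three manifolds.
We then show that the Kronheimer--Mrowka twist on $K3\#K3$ becomes trivial after two stabilizations, which is optimal by a theorem of Lin. This determines all stabilized neck twists on sums of two simply-connected spin elliptic surfaces and answers a question of Konno. It also allows us to prove that the boundary Dehn twist on the punctured $E(6)$ is nontrivial.
\end{abstract}

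\maketitle

\section{Main results}

\subsection{Summary}

A diffeomorphism is \emph{exotic} if it is isotopic to the identity through homeomorphisms but not through diffeomorphisms.
Kronheimer and Mrowka~\cite{KM} showed that the Dehn twist along the neck of $K3\#K3$ is exotic, and Lin~\cite{Lin} showed that it stays exotic after one connected sum with $S^2\times S^2$.
The most general result of the first kind known to us is due to Konno~\cite[Theorem~1.1]{Kon}. It says that the neck twist on $X_1\#X_2$ is exotic if each $X_i$ is simply-connected and spin, has signature $16$ mod $32$, and has a mod 2 basic class divisible by $8$.

We prove the following.
\begin{itemize}
\item[(i)] The divisibility and signature hypotheses can be replaced by a weaker condition on the set of all mod 2 basic classes, and a third summand can be added (Theorem~\ref{thm:main}).
\item[(ii)] The twist on $K3\#K3$ does not survive a second stabilization. The neck twist on a sum of two spin elliptic surfaces survives the first one only if both are homotopy $K3$ surfaces (Theorems~\ref{thm:two} and~\ref{thm:elliptic}).
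\item[(iii)] New boundary Dehn twists are nontrivial, including the one on the punctured $E(6)$ (Theorem~\ref{thm:boundary}).
\end{itemize}
We do not decide whether the unstabilized twist on $E(2k)\#E(2l)$ is always exotic; see Section~\ref{sec:questions}.

Throughout, $X$, $X'$ and $X_i$ denote closed, oriented, simply-connected, smooth spin 4-manifolds.

\subsection{Dehn twists on connected sums}

We identify a spin$^c$ structure on $X$ with its first Chern class $c\in 2H^2(X;\Z)$, and put
\[
\ind_X(c)=\frac{c^2-\sigma(X)}{8},\qquad d(c)=2\,\ind_X(c)-1-b^+(X).
\]
We call $c$ a \emph{mod 2 basic class} if $d(c)=0$ and $\SW(X,c)$ is odd.

\begin{defi}
\label{defi:weight}
A \emph{weight} on $X$ is a finitely supported function $n:2H^2(X;\Z)\to\Z$ such that
\begin{equation}
\label{eq:moments}
\sum_c n(c)\langle c,h\rangle=\sum_c n(c)\langle c,h\rangle^3=0\quad\text{for all }h\in H_2(X;\Z).
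\end{equation}
Its \emph{index} is $I(n)=\sum_c n(c)\,\ind_X(c)$.
When $b^+(X)\equiv3\bmod4$, we say that $n$ is \emph{basic} if $\sum_c n(c)$ is odd and every $c$ with $n(c)$ odd is a mod 2 basic class.
\end{defi}

\begin{thm}
\label{thm:main}
Suppose that $X_1$ and $X_2$ have basic weights of index $2$ mod $4$.
\begin{enumerate}
\item The Dehn twist $\delta$ along the neck of $X_1\#X_2$ is exotic.
\item If $X_3$ has a basic weight of index $0$ mod $4$ and $b^+(X_1\#X_2\#X_3)\equiv13\bmod16$, then the twist along the neck of $X_1\#(X_2\#X_3)$ is also exotic.
\end{enumerate}
\end{thm}

Here is a special case that is easy to check.

\begin{cor}
\label{cor:four}
For $i=1,2$, suppose that $\sigma(X_i)\equiv16\bmod32$, and that one can choose an odd number of mod 2 basic classes of $X_i$, each divisible by $4$, whose sum is divisible by $8$. Then the neck twist on $X_1\#X_2$ is exotic.
\end{cor}

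Choosing one class on each side gives \cite[Theorem~1.1]{Kon}. Both parts of Theorem~\ref{thm:main} have examples outside that result.

\begin{ex}[See Section~\ref{sec:examples}]
Part (1) applies to infinitely many manifolds homeomorphic to $E(6)$ that have no mod 2 basic class divisible by $4$.
Part (2) applies to
\[
E(8k+2)\#E(8l+2)\#E(8m+4)_{p,q}
\]
for all $k,l,m\geq0$ and all coprime positive odd $p,q$ with $(p,q)\neq(1,1)$. For instance, the Kronheimer--Mrowka twist is still exotic on $K3\#K3\#E(4)_{1,3}$. For the spin$^c$ structures used on these triple sums, the nonequivariant invariant of \cite{KM,Kon} takes values in $\pi_4^s=0$.
\end{ex}

\subsection{Stabilization}

Write $\mathring X$ for the complement of an open ball in $X$, and put $\Gamma(X)=\pi_0(\Diff_\partial(\mathring X))$. Let $\delta_X\in\Gamma(X)$ be the class of the boundary Dehn twist.
It is topologically trivial, and it becomes smoothly trivial after sufficiently many stabilizations~\cite{OP}. For $X=K3$ one stabilization is not enough~\cite{Lin}, and we know of no earlier explicit upper bound. (The effect of a second stabilization on the $\Pin(2)$-equivariant invariant is studied in~\cite{Qiu}.)

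\begin{thm}
\label{thm:two}
Let $X=kK3\#m(S^2\times S^2)$ with $k\geq0$ and $m\geq2$. Then $\delta_X=1$.
\end{thm}

\begin{thm}
\label{thm:elliptic}
Let $n,m\geq2$ be even, let $(p,q)$ and $(r,s)$ be pairs of coprime positive odd integers, and let $j\geq1$. The Dehn twist along the first neck of
\[
E(n)_{p,q}\#E(m)_{r,s}\#j(S^2\times S^2)
\]
is exotic if $n=m=2$ and $j=1$. In all other cases it is smoothly isotopic to the identity.
\end{thm}

The exotic case is deduced from Lin's theorem. The other cases give a negative answer to \cite[Question~5.2]{Kon}.

\subsection{Boundary Dehn twists on punctured 4-manifolds}

Let $\BF(X,c)\in\pi^s_{d(c)+1}$ be the nonequivariant Bauer--Furuta invariant, and let $\eta$ generate $\pi_1^s$.

\begin{thm}
\label{thm:boundary}
We have $\delta_X\neq1$ under either of the following conditions.
\begin{enumerate}
\item There is a weight $n$ of index $2$ mod $4$ such that $\eta\cdot\BF(X,c)\neq0$ whenever $n(c)$ is odd.
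\item $\sigma(X)=-16k$ and $b^+(X)=4k-1$ with $k\geq3$ odd, and $\SW(X,0)\equiv2\bmod4$.
\end{enumerate}
\end{thm}

By Lemma~\ref{lem:four}, part (1) contains \cite[Theorem~1.3]{Kon}.
Part (2) applies to $E(6)$ and $E(6)_{1,3}$, which have $\SW(X,0)=\pm6$ and are not covered by \cite[Example~4.6]{Kon}. Thus the boundary twist distinguishes $E(6)$ from the homeomorphic manifold $3K3\#2(S^2\times S^2)$.

\subsection{Methods}

The proofs in \cite{KM,Kon} choose a framing of the Dirac index over a circle and then apply a gluing theorem for families. We use neither step.
Dehn twists along 3-spheres become trivial after adding a non-spin summand such as $\CPbar$; see \cite{Gia} and \cite[Appendix~A]{OP}. An isotopy from $\delta$ to the identity therefore gives two trivializations on the blow-up, and hence a bundle over $S^2$.
We compute the first Chern class of its Dirac index for all spin$^c$ structures at once, up to an unknown odd cubic polynomial. Weights are designed to cancel this polynomial. The relation $(L-1)^4=0$ in \cite[Section~2]{Kon} is the prototype of this cancellation.

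The resulting formula contradicts a parity constraint of the type found by Baraglia and Konno~\cite{BK}. For three summands we obtain such a constraint by applying Rokhlin's theorem to the moduli space, with the spin structure of Sasahira~\cite{Sas}. This parallels Bauer's nonvanishing theorem for sums of four manifolds~\cite{Bau}.

Theorem~\ref{thm:two} uses no gauge theory. As in Lindblad~\cite{Lind}, we write $\delta_{K3}$ as the commutator of a holomorphic and an antiholomorphic involution. We then apply the stable isotopy theorem of Auckly--Kim--Melvin--Ruberman--Schwartz~\cite{AKMRS} to reflections in spheres of both positive and negative square. The idea of comparing reflections through stable isotopies of spheres comes from~\cite{AKMR}.

\section{A family over the 2-sphere}

\subsection{Spin lifts}

The Dehn twist along an embedded $S^3\times[0,1]$ is $(y,t)\mapsto(\alpha(t)y,t)$, extended by the identity. Here $\alpha$ is a noncontractible based loop in $\SO(4)$.
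Let $\Diff^{\mathrm{spin}}(X)$ be the group of orientation-preserving diffeomorphisms together with a lift to the double cover $P$ of the oriented frame bundle. Write $-1$ for the deck transformation. The next two lemmas are standard; compare \cite[Section~2]{KM}.

\begin{lem}
\label{lem:spin}
Taking the lift that is the identity over the removed ball gives an isomorphism $\Gamma(X)\cong\pi_0(\Diff^{\mathrm{spin}}(X))$. It sends $\delta_X$ to $-1$.
\end{lem}

\begin{proof}
Evaluation at a point of $P$ is a fibration $\Diff^{\mathrm{spin}}(X)\to P$ whose fiber is homotopy equivalent to $\Diff_\partial(\mathring X)$. Since $X$ and $\Spin(4)$ are simply-connected, so is $P$. This gives the isomorphism.
The lift of the boundary twist equals $-1$ outside the ball and its collar. Untwisting the collar by rotating the ball deforms it to $-1$ everywhere.
\end{proof}

\begin{lem}
\label{lem:ball}
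Suppose that the neck twist $\delta$ on $X_1\#X_2$ is smoothly isotopic to the identity. Then, after possibly exchanging $X_1$ and $X_2$, it is so relative to a ball in $\mathring X_2$.
\end{lem}

\begin{proof}
One spin lift of $\delta$ is the identity over $\mathring X_1$, and the other is the identity over $\mathring X_2$. Lifting the isotopy shows that one of them is trivial in $\pi_0(\Diff^{\mathrm{spin}})$. Apply Lemma~\ref{lem:spin} with a ball on the corresponding side.
\end{proof}

\subsection{The family and its Dirac index}

For a family of spin$^c$ 4-manifolds over $S^2$, the \emph{Dirac degree} is the value on $[S^2]$ of the first Chern class of the index bundle.

\begin{prop}
\label{prop:family}
Let $X=X_1\#X_2$, and suppose that $\delta$ is smoothly isotopic to the identity relative to a ball in $\mathring X_2$. Then there is a smooth bundle $M\to S^2$ with fiber $X\#\CPbar$ that has the following property.
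For each $c\in2H^2(X;\Z)$, there is a families spin$^c$ structure with first Chern class $c+E$ on the fiber and with Dirac degree
\begin{equation}
\label{eq:degree}
\kappa(c)=f(c)\pm\tfrac12\,\ind_{X_1}(c|_{X_1}).
\end{equation}
Here $E$ is a generator of $H^2(\CPbar;\Z)$, the function $f$ is the sum of a rational linear form and a rational cubic form, and the sign does not depend on $c$.
\end{prop}

\begin{proof}
We first construct $M$. Form $Y=X_2\#\CPbar$ inside the ball fixed by the isotopy, and let $C\subset Y$ be the exceptional sphere. Let $y_0\in Y$ be the point at which $X_1$ is attached. Write $S^2=D_+\cup D_-$ as a union of hemispheres.
Push $C$ off itself and join the push-off to $y_0$ by an arc. This gives a smooth map $\phi:S^2\to Y$ in the class $[C]$ that is constant at $y_0$ on $D_-$. It is transverse to $C$, and $\phi^{-1}(C)$ is a single point $b_0$.

A trivialization of $\phi^*TY$ over $D_+$ gives small embeddings $\iota_b:D^4\to Y$ centered at $\phi(b)$, for $b\in D_+$. Their images form a tube $D^4\times D_+\subset Y\times D_+$. Replace this tube by $\mathring X_1\times D_+$.
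Since $w_2(Y)[C]\neq0$, over $\partial D_+$ the embeddings $\iota_b$ differ from a constant embedding by a noncontractible loop in $\SO(4)$. The resulting bundle over $\partial D_+$ is therefore the mapping torus of $\delta$.
The given isotopy extends it over $D_-$, preserving the product structure on the punctured $\CPbar$. This defines $M$.

Next we construct a submanifold dual to $w_2$. In $Y\times S^2$, the submanifold $C\times S^2$ meets the graph of $\phi$ transversely at one point. In the coordinates of the tube it is locally the graph of a map $D^4\to D_+$, and we isotope this map to be constant near $0$. With the tube taken thin enough, $C\times S^2$ then meets it exactly in $D^4\times\{b_0\}$.
Replacing this disk by $\mathring X_1\times\{b_0\}$ gives a closed oriented submanifold
\[
Z\subset M,\qquad Z\cong(C\times S^2)\#\epsilon X_1,
\]
where $\epsilon=\pm1$ records the orientation. Let $e\in H^2(M;\Z)$ be its Poincar\'e dual. On a fiber over $D_-$, it restricts to a generator $E$ of $H^2(\CPbar;\Z)$.

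Fix $p\in C$ away from $\phi(b_0)$, and let $\Sigma=\{p\}\times S^2\subset Z$. This is a section of $M$, so
\[
H_2(M;\Z)=H_2(X\#\CPbar;\Z)\oplus\Z[\Sigma].
\]
Both the vertical tangent bundle $T^vM$ and the normal bundle of $Z$ are trivial along $\Sigma$. Hence $w_2(T^vM)=e\bmod2$, since the two classes agree on the fiber and on $\Sigma$.
For $c\in2H^2(X;\Z)$, let $\tilde c\in2H^2(M;\Z)$ be the extension that vanishes on $C$ and $\Sigma$. It depends linearly on $c$. Then $\tilde c+e$ is the first Chern class of a spin$^c$ structure on $T^vM$.

The class $\tilde c|_Z$ vanishes on $C$ and $\Sigma$, and equals $c|_{X_1}$ on $\mathring X_1$. The class $e|_Z$ vanishes on $\Sigma$. It also vanishes on $\mathring X_1$, which lies in a fiber and so has trivial normal bundle.
Put $p_1=p_1(T^vM)=p_1(M)$. Evaluating on $[M]$, we obtain
\[
\tilde c^{\,2}e=\epsilon\,(c|_{X_1})^2,\qquad \tilde c\,e^2=e^3=0,\qquad p_1e=3\sigma(Z)+e^3=3\epsilon\,\sigma(X_1).
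\]
The families index theorem now gives
\[
\kappa(c)=\frac{(\tilde c+e)^3-p_1(\tilde c+e)}{48}
=\frac{\tilde c^{\,3}-p_1\tilde c}{48}+\epsilon\,\frac{(c|_{X_1})^2-\sigma(X_1)}{16},
\]
which is \eqref{eq:degree}.
\end{proof}

\section{Detecting Dehn twists}

\subsection{The parity of the Dirac degree}
\label{subsec:parity}

Consider a smooth spin$^c$ family over $S^2$ with closed simply-connected fiber $(Y,\mathfrak s)$, where $b^+=b^+(Y)>1$. Let $r$ be the complex index of the Dirac operator and $\kappa$ the Dirac degree.
The local system $H^2(Y;\R)$ over $S^2$ is trivial, and hence so is the bundle $H^+$.

By \cite{BF,BK}, a finite-dimensional approximation of the monopole map is a fiberwise $S^1$-equivariant map
\[
\Psi:V\oplus\underline\R^m\longrightarrow\underline\C^N\oplus\underline\R^m\oplus\underline\R^{b^+},
\]
where $V$ is a complex bundle of rank $N+r$ and degree $\kappa$. The map is defined on a disk bundle, has no zeros on its boundary, and restricts to the inclusion on $\underline\R^m$.
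On one fiber it represents $\BF(Y,\mathfrak s)$. For a small nonzero $\theta\in\R^{b^+}$, the circle acts freely on $\Psi^{-1}(\theta)$, and the quotient over one fiber computes $\SW(Y,\mathfrak s)$.

Part (1) below is essentially known; compare \cite[Corollary~1.3]{BK} and \cite[Lemma~3.2]{Kon}.

\begin{prop}
\label{prop:parity}
Suppose that $\kappa$ is odd.
\begin{enumerate}
\item We have $\eta\cdot\BF(Y,\mathfrak s)=0$.
\item If $d(\mathfrak s)=2$, $r\equiv0\bmod8$ and $\SW(Y,\mathfrak s)=0$, then $\BF(Y,\mathfrak s)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The Thom space of $V\oplus\underline\R^m$ has two cells besides the base point. Since $w_2(V)\neq0$, the attaching map is $\eta$. The map $\Psi$ extends $\BF(Y,\mathfrak s)$ from the bottom cell to the Thom space, so its composition with $\eta$ is null.

(2) Perturb $\Psi$ equivariantly to be transverse to $\theta$. Then $\cM=\Psi^{-1}(\theta)/S^1$ is a closed oriented 4-manifold with a map $\pi:\cM\to S^2$. Let $L\to\cM$ be the line bundle associated with the standard representation of $S^1$. Put $u=c_1(L)$, and let $x$ be the pullback of the generator of $H^2(S^2;\Z)$.
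Write $V=\underline\C^{N+r-1}\oplus\lambda$ with $\deg\lambda=\kappa$. The derivative of $\Psi$ gives a stable isomorphism
\begin{equation}
\label{eq:tangent}
T\cM\cong L^{\oplus(r-1)}\oplus(L\otimes\pi^*\lambda).
\end{equation}
Thus $w_2(\cM)=x$ and $p_1(\cM)=ru^2+2\kappa ux$.
We have $ux[\cM]=\pm\SW(Y,\mathfrak s)=0$, so $u^2[\cM]$ is even by the Wu formula. It follows that $3\sigma(\cM)=r\,u^2[\cM]$ is divisible by $16$.

Let $F=\pi^{-1}(b)$ be a regular fiber, and trivialize $\lambda$ away from $b$. On $\cM\setminus F$, the right-hand side of \eqref{eq:tangent} becomes $L^{\oplus r}$. The square root $L^{r/2}$ of its determinant defines a spin structure. As $\kappa$ is odd, this spin structure extends across no component of $F$.
In this situation Rokhlin's theorem for characteristic surfaces \cite[Chapter~XI]{Kir} states that
\[
\sigma(\cM)-F\cdot F\equiv8\,\mathrm{Arf}(F')\bmod16,
\]
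where $F'$ is a nearby fiber with the induced spin structure. Since $F\cdot F=0$, we get $\mathrm{Arf}(F')=0$.

The group $\Omega_2^{\Spin}(\CP^\infty)\cong\Z/2\oplus\Z$ is detected by the Arf invariant and the degree, and $u[F']=0$. Hence $F'$ bounds a spin 3-manifold $W$ over which $L$ extends.
The stable spin isomorphism $TF'\cong L^{\oplus r}$ extends over $W$, because the stable spin group is 2-connected. The pullback of $L$ to its own circle bundle is canonically trivial. That circle bundle over $W$ is therefore a framed null-bordism of the corresponding fiber of $\Psi^{-1}(\theta)$. By the Pontryagin--Thom construction, $\BF(Y,\mathfrak s)=0$.
\end{proof}

\subsection{Dehn twists on connected sums}

We use the following results of Bauer \cite[Theorem~1.1 and Section~4]{Bau}. The invariant $\BF$ is multiplicative under connected sum, and it is unchanged on passing from $(X,c)$ to $(X\#\CPbar,c\pm E)$. If $b^+(X)\equiv3\bmod4$ and $c$ is a mod 2 basic class, then $\BF(X,c)=\eta$. Recall also that $\eta^3\neq0$.

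\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the sum of the two or three manifolds $X_i$, and let $n_i$ be the given weights. Put
\[
n(c)=\prod_i n_i(c|_{X_i}).
\]
This is a weight on $X$. Indeed, expand $\langle c,h\rangle$ or $\langle c,h\rangle^3$ according to the summands. Each monomial has degree $1$ or $3$ in some summand, and is annihilated by \eqref{eq:moments} for that summand.

Since each $\sum_c n_j(c)$ is odd, $\sum_c n(c)\,\ind_{X_i}(c|_{X_i})$ is an odd multiple of $I(n_i)$. Thus, if $X'$ is the manifold on either side of the neck, then
\begin{equation}
\label{eq:side}
\sum_c n(c)\,\ind_{X'}(c|_{X'})\equiv2\bmod4.
\end{equation}

Suppose that $\delta$ is smoothly isotopic to the identity. Lemma~\ref{lem:ball} and Proposition~\ref{prop:family} give a family satisfying \eqref{eq:degree} for one of the two sides. Cubes of linear forms span the rational cubic forms, so $\sum_c n(c)f(c)=0$. By \eqref{eq:side}, the integer $\sum_c n(c)\kappa(c)$ is odd. Hence there is a class $c$ for which both $n(c)$ and $\kappa(c)$ are odd. Each $c|_{X_i}$ is then a mod 2 basic class.

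In case (1), we have $\BF(X\#\CPbar,c+E)=\eta^2$, which contradicts Proposition~\ref{prop:parity}(1).
In case (2), this invariant is $\eta^3$ and the formal dimension is $2$. The Dirac index is $(b^+(X)+3)/2\equiv0\bmod8$, and the Seiberg--Witten invariant vanishes because the $X_i$ have $b^+>0$. This contradicts Proposition~\ref{prop:parity}(2).

Finally, $\delta$ acts trivially on homology, so it is topologically isotopic to the identity by \cite{Qui,GGHKP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}(1)]
If $\delta_X=1$, then Proposition~\ref{prop:family} applies with $X_1=X$ and $X_2=S^4$. It gives $\sum_c n(c)\kappa(c)=\pm I(n)/2$, which is odd. So $n(c)$ and $\kappa(c)$ are both odd for some $c$, contradicting Proposition~\ref{prop:parity}(1).
\end{proof}

Corollary~\ref{cor:four} follows from Theorem~\ref{thm:main} and the next lemma.

\begin{lem}
\label{lem:four}
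Let $S\subset4H^2(X;\Z)$ be a finite set of odd cardinality whose sum is divisible by $8$. Then there is a weight $n$ that is odd exactly on $S$ and has $I(n)\equiv\sigma(X)/8\bmod4$.
If $S$ consists of mod 2 basic classes, then $b^+(X)\equiv3\bmod4$ and $n$ is basic.
\end{lem}

\begin{proof}
Write $[c]$ for the indicator function of $c$. For $c\in4H^2(X;\Z)$, put $m_c=[c]-8[c/2]$. Summing the functions $1$, $\langle\cdot,h\rangle$, $\langle\cdot,h\rangle^3$ and the self-intersection against $m_c$ gives, respectively,
\[
-7,\qquad -3\langle c,h\rangle,\qquad 0,\qquad -c^2.
\]
The last number is divisible by $32$, as the intersection form is even.

Put $s=\frac12\sum_{c\in S}c\in4H^2(X;\Z)$ and $n=\sum_{c\in S}m_c-2m_s$. Then $n$ satisfies \eqref{eq:moments} and is odd exactly on $S$. Modulo $4$, its index is an odd multiple of the even integer $\sigma(X)/8$.
For $c\in S$ the index $\ind_X(c)$ is even, so $d(c)=0$ implies $b^+(X)\equiv3\bmod4$.
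\end{proof}

\section{Stabilization}

\subsection{Reflections}

Extension by the identity defines a homomorphism $\Gamma(X)\to\Gamma(X\#X')$, which we omit from the notation. The following relations are well known.

\begin{lem}
\label{lem:sum}
We have $\delta_{X\#X'}=\delta_X\delta_{X'}$ and $\delta_{S^2\times S^2}=1$.
\end{lem}

\begin{proof}
Suppose that the circle acts on a 4-manifold bounded by 3-spheres, rotating each boundary sphere once in one plane. The action then gives an isotopy, relative to the boundary, from the product of the boundary twists to the identity.
Apply this to $S^4$ minus three balls centered on the fixed 2-sphere of a rotation, and recall that each twist has order at most two. For the second relation, rotate one factor of $S^2\times S^2$.
\end{proof}

An embedded sphere $S$ of square $\pm2$ has a neighborhood diffeomorphic to $T^*S^2$, with one of its two orientations. The model Picard--Lefschetz twist defines a diffeomorphism $\tau_S$ supported there, which we call the \emph{reflection} in $S$. It acts on homology as the orthogonal reflection $s_v$ in $v=[S]$.
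The identification of the neighborhood is unique up to isotopy and the action of $\mathrm O(3)$, and the model twist commutes with $\mathrm O(3)$. Hence the isotopy class of $\tau_S$ depends only on the unoriented submanifold $S$.

We need three published results.
\begin{enumerate}
\item[(W1)] Every primitive class in $H_2(K3\#(S^2\times S^2);\Z)$ is represented by an embedded sphere with simply-connected complement \cite[Theorem~3]{Wal}.
\item[(W2)] Every isometry of $H_2(K3;\Z)$ is a product of reflections $s_v$ with $v^2=\pm2$. This is also due to Wall; see \cite[Chapter~14, Theorem~2.2]{Huy}.
\item[(S)] In a closed simply-connected 4-manifold, consider two embedded spheres with simply-connected complements that represent the same non-characteristic class. They become smoothly isotopic after one connected sum with $S^2\times S^2$, performed away from both \cite{AKMRS}.
\end{enumerate}

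Put $Y=K3\#(S^2\times S^2)$ and $G=\Gamma(Y\#(S^2\times S^2))$. A \emph{root} is a class $v\in H_2(K3;\Z)$ with $v^2=\pm2$. Roots are primitive, so they are not characteristic in the spin manifold $Y$.
By (W1), a root $v$ is represented by a sphere $S\subset\mathring Y$ with simply-connected complement. Let $\rho_v\in G$ be the image of $\tau_S\in\Gamma(Y)$.

\begin{lem}
\label{lem:reflections}
The element $\rho_v$ does not depend on $S$, and $\rho_{-v}=\rho_v$. If $g\in\Gamma(Y)$ preserves $H_2(K3;\Z)$, then $g\rho_vg^{-1}=\rho_{g_*v}$ in $G$.
\end{lem}

\begin{proof}
By (S), two choices of $S$ are isotopic in $Y\#(S^2\times S^2)$. The track of the isotopy has dimension three, so it can be made to miss a point, and hence the removed ball. By isotopy extension, the two reflections agree in $G$.
The remaining assertions follow by representing $-v$ by $S$ with the opposite orientation, and $g_*v$ by $g(S)$.
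\end{proof}

\subsection{Two involutions of the $K3$ surface}

Let $U$ be the space of ternary sextic forms defining smooth plane curves. For $F\in U$, the double cover $w^2=F(z)$ of $\CP^2$ is a $K3$ surface, and these form a smooth family over $U$.
Take $F=z_0^6+z_1^6-z_2^6$. This surface has the commuting orientation-preserving involutions
\[
a(z,w)=(z,-w),\qquad \gamma(z,w)=(\bar z,\bar w).
\]
Let $h$ be the class of the preimage of a line, so that $h^2=2$. The quotient by $a$ is $\CP^2$, so the $a$-invariant part of $H_2(K3;\Q)$ is spanned by $h$. Therefore
\begin{equation}
\label{eq:action}
a_*=-s_h,\qquad \gamma_*h=-h.
\end{equation}
By Lemma~\ref{lem:spin}, spin lifts of $a$ and $\gamma$ define elements $\hat a,\hat\gamma\in\Gamma(K3)$. The first part of the next lemma is an instance of the construction in~\cite{Lind}.

\begin{lem}
\label{lem:involutions}
For any choice of lifts, $[\hat a,\hat\gamma]=\delta_{K3}$. For a suitable choice, $\hat a$ is a product of elements $\tau_S^{\pm1}$, where each $S$ is a $(-2)$-sphere in the punctured $K3$ with simply-connected complement.
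\end{lem}

\begin{proof}
The commutator of the lifts covers the identity, so it is $\pm1$. Both involutions fix a real point of the ramification curve. In suitable coordinates there, their derivatives are
\[
\mathrm{diag}(-1,-1,1,1)\quad\text{and}\quad\mathrm{diag}(1,-1,1,-1).
\]
The lifts of these matrices to $\Spin(4)$ are $\pm e_1e_2$ and $\pm e_2e_4$, which anticommute. So the commutator is $-1$, which corresponds to $\delta_{K3}$.

The involution $a$ is the monodromy along the loop $t\mapsto e^{2\pi it}F$ in $U$. Since $U$ is the complement of the irreducible discriminant hypersurface in a vector space, $\pi_1(U)$ is normally generated by any one meridian. The monodromy of a meridian is the reflection in a vanishing sphere $S$.
Choose the meridian near a sextic with one ordinary cusp. Then $S$ is one of the two spheres in the Milnor fiber of an $A_2$ singularity, and the other meets it transversely once. Thus the meridian of $S$ bounds a disk in the complement, which is therefore simply-connected.

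It follows that $a$ is isotopic to a product of conjugates of $\tau_S^{\pm1}$. Move the corresponding spheres off the removed ball. The product then defines an element of $\Gamma(K3)$, which is the class of a spin lift of $a$.
\end{proof}

\subsection{Two stabilizations}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We first show that $\delta_{K3}=1$ in $G$. Let $A\subset G$ be the subgroup generated by all the $\rho_v$. By Lemma~\ref{lem:involutions}, we may take $\hat a\in A$. Put
\[
b=\hat a\rho_h\in A.
\]
This element comes from $\Gamma(Y)$, and by \eqref{eq:action} it acts as $-1$ on $H_2(K3;\Z)$. Lemma~\ref{lem:reflections} gives $b\rho_vb^{-1}=\rho_{-v}=\rho_v$ for every root $v$. So $b$ is central in $A$.

By (W2), write $\gamma_*=s_{v_1}\cdots s_{v_l}$, and put $g=\rho_{v_1}\cdots\rho_{v_l}\in A$. By Lemma~\ref{lem:reflections}, conjugation by $\hat\gamma$ and conjugation by $g$ agree on the generators of $A$, and hence on $A$. Consequently,
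\[
\hat\gamma b\hat\gamma^{-1}=gbg^{-1}=b,\qquad \hat\gamma\rho_h\hat\gamma^{-1}=\rho_{-h}=\rho_h.
\]
Thus $\hat\gamma$ commutes with $\hat a=b\rho_h^{-1}$, and $\delta_{K3}=[\hat a,\hat\gamma]=1$ in $G$.

Now let $X=kK3\#m(S^2\times S^2)$ with $m\geq2$. By Lemma~\ref{lem:sum}, $\delta_X$ is the product of the twists around the $k$ punctured $K3$ summands. Each of these summands lies in a copy of the punctured $K3\#2(S^2\times S^2)$ inside $\mathring X$. So each factor is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
Gompf \cite[Corollary~8]{Gom} proved that simply-connected elliptic surfaces dissolve after one stabilization. In the spin case this means
\begin{equation}
\label{eq:dissolve}
E(2k)_{p,q}\#(S^2\times S^2)\cong kK3\#k(S^2\times S^2).
\end{equation}
By Lemma~\ref{lem:sum}, moving an $S^2\times S^2$ summand across the neck does not change the isotopy class of the twist.

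We may assume $n\geq m$. Move all $j$ summands to the side of $E(n)_{p,q}$. By \eqref{eq:dissolve}, this side becomes
\[
\tfrac n2K3\#\left(\tfrac n2+j-1\right)(S^2\times S^2).
\]
Theorem~\ref{thm:two} shows that the twist is trivial unless $n=2$ and $j=1$.

If $n=m=2$ and $j=1$, apply \eqref{eq:dissolve} on one side, move the resulting $S^2\times S^2$ across the neck, and apply \eqref{eq:dissolve} on the other side. This identifies the twist with the once stabilized twist on $K3\#K3$, which is exotic by~\cite{Lin}.
\end{proof}

\subsection{An application to detection}

Theorem~\ref{thm:two} produces non-spin families over $S^2$ whose fibers have vanishing Seiberg--Witten invariants. We compare a given family with one of these and divide by charge conjugation. For other uses of this symmetry in families, see \cite{Lin,Bar}.

\begin{proof}[Proof of Theorem~\ref{thm:boundary}(2)]
Put $X'=kK3\#(k-1)(S^2\times S^2)$. It has the same $b^+$ and $\sigma$ as $X$, and $\SW(X',0)=0$. Since $k\geq3$, Theorem~\ref{thm:two} gives $\delta_{X'}=1$. Suppose that $\delta_X=1$ too.

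By Lemma~\ref{lem:spin}, there is a path from $1$ to $-1$ in $\Diff^{\mathrm{spin}}(X)$. Its image is a loop of diffeomorphisms, which defines a bundle over $S^2$ with fiber $X$ and non-spin vertical tangent bundle. Its vertical $w_2$ is thus the pullback of the generator of $H^2(S^2;\Z/2)$. So it has a families spin$^c$ structure whose determinant is pulled back from a Hermitian line bundle $\xi\to S^2$ of degree one.

Each unit vector of $\xi_b$ determines a quaternionic structure on the spinors over $b$. Hence the spinors are left modules over the bundle of quaternion algebras $\cH=\underline\C\oplus\xi$. The monopole map is equivariant under the bundle of groups $\cG=S(\underline\C)\cup S(\xi)\subset\cH$, whose fiber is $\Pin(2)$.

A nonzero bundle of $\cH$-modules over a surface has a nowhere-vanishing section, so by induction every such bundle of finite rank is free. Using $\cH$-submodules for the finite-dimensional approximation, we obtain a $\cG$-equivariant map
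\[
\Psi:\cH^{N+k}\oplus\tilde\R^m\longrightarrow\cH^N\oplus\tilde\R^m\oplus\tilde\R^{4k-1},
\]
where $\tilde\R$ is the sign representation. It is the inclusion on $\tilde\R^m$, and it has no zeros on a sphere bundle $\mathbb S$ of the domain.
The manifold $X'$ gives a map $\Psi'$ of the same form. After stabilizing and rescaling, we may use the same $N$, $m$ and $\mathbb S$ for both.

The linear homotopy between $\Psi|_{\mathbb S}$ and $\Psi'|_{\mathbb S}$ has no zeros in $\tilde\R^m$, and $\cG$ acts freely elsewhere. So we can perturb it equivariantly, keeping its ends fixed, to be transverse to zero. The quotient of its zero set by $\cG$ is a closed surface $\Sigma$ with a map $\pi:\Sigma\to S^2$. Stably,
\[
T\Sigma\cong k\cH'-4k\ell.
\]
Here $\cH'$ and $\ell$ are the bundles obtained from $\cH$ and $\tilde\R$ by dividing by $\cG$, and one copy of $\ell$ comes from the Lie algebra of $\cG$.

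Right multiplication makes $\cH'$ a $\pi^*\cH$-module of rank one, so $\cH'\cong\pi^*\cH$. Therefore $\Sigma$ is oriented and $w_2(\Sigma)=k\,\pi^*w_2(\xi)$. An oriented closed surface has $w_2=0$, and $k$ is odd. So $\deg\pi$ is even.

On the other hand, over a regular value of $\pi$, the signed number of $S^1$-orbits of zeros of the homotopy is the difference of the Seiberg--Witten counts of $\Psi$ and $\Psi'$. This number is $\pm\SW(X,0)$. Each point of $\Sigma$ accounts for two such orbits. They have the same sign, because $\Pin(2)$ preserves the orientations of $\mathbb H^k$ and $\tilde\R^{4k}$. Hence $\SW(X,0)=\pm2\deg\pi\equiv0\bmod4$, a contradiction.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Summands without divisible basic classes}

\begin{prop}
\label{prop:links}
There are infinitely many manifolds homeomorphic to $E(6)$ that have a basic weight of index $2$ mod $4$ but no mod 2 basic class divisible by $4$. There is also one that satisfies the hypothesis of Corollary~\ref{cor:four} but has no mod 2 basic class divisible by $8$.
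\end{prop}

\begin{proof}
Let $S\subset\Z^4$ be a finite set such that the points $0$ and $\pm v$, for $v\in S$, have pairwise distance at least $5$ in the maximum norm. Let $e_1,\dots,e_4$ be the standard basis, and put
\[
w=e_2+e_3,\qquad \lambda=1+\sum_{v\in S}\left(t^{v-w}+t^{w-v}-2\right).
\]
Levine~\cite{Lev} showed that the product of a link polynomial with a symmetric Laurent polynomial of value $1$ at $(1,\dots,1)$ is again a link polynomial. The open chain of four unknots has Alexander polynomial $(t_2-1)(t_3-1)$. So some four-component link $L$ has Alexander polynomial $\lambda\cdot(t_2-1)(t_3-1)$, up to units.

Form the link surgery manifold $X$ by gluing the complements of regular fibers in $E(1),E(2),E(2),E(1)$ to $S^1\times(S^3\setminus\nu L)$. Let $T_i$ be the product of $S^1$ with the $i$-th meridian, and let $t^v$ stand for the class $c_v=2\sum_iv_i\mathrm{PD}[T_i]$.
By \cite[Theorem~3.3]{FS}, $X$ is simply-connected. Its Seiberg--Witten polynomial is the symmetrized Alexander polynomial of $L$ times one factor $(t_i^{1/2}-t_i^{-1/2})^{n-1}$ for each piece $E(n)$. Thus
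\[
\SW_X=\pm\lambda\cdot(t_2-2+t_2^{-1})(t_3-2+t_3^{-1}).
\]
The basic classes are even, so $X$ is spin. It has $\chi=72$ and $\sigma=-48$, so it is homeomorphic to $E(6)$. Every $c_v$ has square zero, and hence $d(c_v)=0$.

The $[T_i]$ form a basis of a direct summand of $H_2(X;\Z)$. Indeed, dual classes are given by Seifert surfaces of the components of $L$, punctured along the other components and capped off in the simply-connected fiber complements.

Modulo $2$, we have $\SW_X=\lambda\cdot(t_2+t_2^{-1})(t_3+t_3^{-1})$. By the choice of $S$, there is no cancellation in this product. So $c_v$ is a mod 2 basic class for each $v\in S$. Moreover, every mod 2 basic class is some $c_u$, where $u=\pm e_2\pm e_3$ or $u\in\pm S+2\Z e_2+2\Z e_3$.

Take $S=\{0,N\}^4\setminus\{0\}$ with $N\geq5$ odd. No such $u$ is divisible by $2$, so no mod 2 basic class is divisible by $4$.
For $v\in S$ with $j$ nonzero coordinates, put $n(c_v)=(-1)^j$, and let $n$ vanish elsewhere. A fourth finite difference annihilates every polynomial $g$ of degree at most three. Hence
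\[
\sum_c n(c)g(c)=-g(0)
\]
for all such $g$. It follows that $n$ is a basic weight with $I(n)=-6$. The class $c_{Ne_1}$ has divisibility $2N$, so infinitely many diffeomorphism types occur.

For the last assertion, take $S=\{6e_1,6e_4,6e_1+6e_4\}$. The three classes $c_v$ are divisible by $4$ and their sum is divisible by $8$, while no exponent $u$ is divisible by $4$.
\end{proof}

\subsection{Sums of three elliptic surfaces}

\begin{thm}
Let $k,l,m\geq0$, and let $p,q$ be coprime positive odd integers with $(p,q)\neq(1,1)$. Then the Dehn twist along the first neck of
\[
E(8k+2)\#E(8l+2)\#E(8m+4)_{p,q}
\]
is exotic.
\end{thm}

\begin{proof}
By \cite[Lemma~4.1]{Kon}, each summand has a mod 2 basic class divisible by $8$. Since $\sigma(E(n)_{p,q})=-8n$, Lemma~\ref{lem:four} gives basic weights of indices $2$, $2$ and $0$ mod $4$. The sum has $b^+=16(k+l+m)+13$. So Theorem~\ref{thm:main}(2) applies.
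\end{proof}

\section{Questions}
\label{sec:questions}

\subsection{Questions about elliptic surfaces}

Konno \cite[Question~5.1]{Kon} asks whether the neck twist on $E(2k)\#E(2l)$ is always nontrivial. Theorem~\ref{thm:elliptic} settles every stabilized version of this question. Theorem~\ref{thm:main} does not settle the question itself, because $E(4k)$ and $E(8k+6)$ have no basic weight.

To see this, let $h$ be the class of a section and put $j(c)=\langle c,h\rangle/2$. The Seiberg--Witten polynomial of $E(n)$ is $(t^{1/2}-t^{-1/2})^{n-2}$, where the exponent of $t$ is $j$. So on the mod 2 basic classes, $j$ is odd for $E(4k)$, and $(j^3-j)/6$ is odd for $E(8k+6)$. Both functions are integer-valued, and both are annihilated by every weight. This rules out a basic weight.

\begin{ques}
Is the boundary Dehn twist nontrivial on the punctured $E(4)$, or on the punctured $E(14)$? Is the neck twist on $K3\#E(6)$ exotic?
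\end{ques}

\subsection{Questions about general summands}

Theorem~\ref{thm:main} has no signature hypothesis, but every example we know has $\sigma(X_1)\equiv\sigma(X_2)\equiv16\bmod32$.

\begin{ques}
Does some $X$ with $\sigma(X)\equiv0\bmod32$ have a basic weight of index $2$ mod $4$?
\end{ques}

The proof of Theorem~\ref{thm:two} reaches only those manifolds that dissolve after stabilization.

\begin{ques}
Is the boundary Dehn twist on the punctured $X\#2(S^2\times S^2)$ trivial for every $X$?
\end{ques}

\end{document}
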